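\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\OO{{\mathcal O}}
\def\cA{{\mathcal A}}
\def\cT{{\mathcal T}}
\def\cH{{\mathcal H}}
\def\ft{{\mathfrak t}}
\def\fz{{\mathfrak z}}
\def\ff{{\mathfrak f}}
\def\ii{{\rm i}}
\def\ee{{\rm e}}
\def\one{{\bf 1}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sol}{Sol}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

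\title[Integrality of analytic continuation]{Hypergeometric systems and nonabelian Calabi--Yau quotients: integrality of analytic continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that analytic continuation of Gamma series between any two generic Calabi--Yau GIT quotients of a representation of a connected reductive group is an isometry of integral Grothendieck groups. This holds along every path, so the entire monodromy is integral.
\end{abstract}

\maketitle

\section{Introduction}

Mirror symmetry predicts that birational Calabi--Yau varieties appear as different limits in a single space of K\"ahler parameters. This space should carry a system of differential equations, whose solutions near each limit are described by the Grothendieck group of the corresponding variety. Every limit then provides a lattice in the space of solutions. The prediction is that analytic continuation identifies all of these lattices, together with their Euler pairings.

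\medskip

For crepant resolutions of Gorenstein toric singularities, Borisov and Horja \cite{BH} expressed this in two conjectures on better behaved GKZ systems, one about analytic continuation and one about duality. They were proved by Han \cite{Han} and by Borisov and Han \cite{BHan}; see also \cite{BHmb,CIJ}. These resolutions are GIT quotients of a vector space by a torus. Any two of them are joined by wall crossings, each governed by a one-dimensional Mellin--Barnes integral.

\medskip

The same behavior is expected for quotients by an arbitrary reductive group. This is the integral form of the crepant transformation conjecture \cite{Iritani}, and it underlies brane transport in nonabelian gauged linear sigma models \cite{HR}. Here a single wall crossing may already involve an integral of large dimension. The conjecture has been established for Grassmann flops \cite{LSW,PSW}. For quasi-symmetric representations, where the weights on each line sum to zero, there is also a categorical counterpart \cite{HLS}, compared with GKZ monodromy for tori in \cite{SVdB}. We are not aware of a published result for general nonabelian representations. We prove such a result for Grothendieck groups.

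\medskip

Our data are a nontrivial connected complex reductive group $G$ and a faithful representation $V$ with trivial determinant. Let $b_1,\ldots,b_n$ be the weights of $V$. A character $\theta$ of $G$ is \emph{generic} if all $\theta$-semistable points are stable. Then
$$X_\theta=[V^{ss}_\theta/G]$$
is a smooth Deligne--Mumford stack with trivial canonical bundle. Let $F$ be the torus that rescales the irreducible summands of $V$, with Lie algebra $\ff\subseteq\CC^n$. We write $K(X_\theta)$ for the $F$-equivariant Grothendieck group with \emph{integer} coefficients. The K\"ahler parameter $\tau$ lies in $\fz={\rm Hom}(G,\CC^*)\otimes\CC$, the universal cover of the torus $\cT_G={\rm Hom}(G,\CC^*)\otimes\CC^*$.

\medskip

We define Gamma series $\Gamma_\theta(\tau,s+k)$ for $s\in\ff$ and $k\in\ZZ^n$. They take values in the fiber of $K(X_\theta)$ at $\ee^{2\pi\ii s}\in F$ and converge in a large radius region $\Omega_\theta$. Among their linear combinations is the series
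\begin{equation}\label{principal}
\sum_\sigma \ee^{\la\tau,\sigma\ra}\,
\frac{\prod_{{\rm roots}\ \alpha}\Gamma(1+\alpha(\sigma))}{\prod_{i=1}^n\Gamma(1+b_i(\sigma)+s_i)}
\end{equation}
of nonabelian mirror symmetry. For a torus and $s=0$ they are, up to monomial factors, the series $\Gamma$ of \cite{BH}.

\medskip

\noindent{\bf Theorem I (=\ref{main}).}
There is a proper Zariski closed subset $\Delta\subset\cT_G$ with the following property. Let $\theta_+,\theta_-$ be generic characters, and let $\gamma$ be a path in $\fz$ from $\Omega_{\theta_+}$ to $\Omega_{\theta_-}$ that avoids $\Delta$. Then there is a unique isomorphism of $R(F)$-modules
$$U_\gamma:K(X_{\theta_+})\longrightarrow K(X_{\theta_-})$$
which takes the analytic continuation of every $\Gamma_{\theta_+}(\tau,s+k)$ along $\gamma$ to $\Gamma_{\theta_-}(\tau,s+k)$. It preserves the Euler pairing.

\medskip

The characters need not be adjacent, and they may coincide. Thus $\pi_1(\cT_G\setminus\Delta)$ acts on $K(X_\theta)$ by isometries. Setting $s=0$ gives an integral action on the ordinary Grothendieck group. We also obtain a counterpart of the duality conjecture.

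\medskip

\noindent{\bf Theorem II (=\ref{duality}).}
The Euler pairings of Gamma series with opposite equivariant parameters are rational functions on $\cT_G$, and they do not depend on $\theta$.

\medskip

We do not construct a derived equivalence that induces $U_\gamma$, and we do not determine the smallest possible $\Delta$.

\medskip

The proof passes through the maximal torus $T$. The use of Weyl anti-invariants for this purpose goes back to Ellingsrud--Str\o mme \cite{ES} and Martin \cite{Martin}, and for quantum cohomology see \cite{CKS}. There are three difficulties. A path in $\fz$ need not follow toric wall crossings, so we need the full toric monodromy. A character which is generic for $G$ may lie on a wall for $T$, and $\fz$ may lie inside the toric discriminant. Finally, averaging over the Weyl group introduces denominators. We handle the first with Pochhammer cycles, the second by degenerating a semigroup ring, and the third by treating $K(X_\theta)$ as a quotient of the toric lattice.

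\medskip

Sections \ref{sec:K} and \ref{sec:chi} compare Grothendieck groups and Euler characteristics for $G$ and $T$. Section \ref{sec:gamma} introduces the Gamma series and their differential equations. Section \ref{sec:toric} treats the torus, and Section \ref{sec:anti} counts the anti-invariant solutions. The theorems are proved in Section \ref{sec:thm} and illustrated in Section \ref{sec:ex}.

\section{$K$-theory}\label{sec:K}

In this section we present $K(X_\theta)$ as a quotient of a toric Grothendieck group.

\medskip

Let $L$ be the cocharacter lattice of $T$, let $\ft=L_\CC$, and let $W$ be the Weyl group. Fix a weight basis in each irreducible summand of $V$. We let $W$ permute the indices within each summand in such a way that $b_{w(i)}=wb_i$. The $b_i$ generate $L^\vee$ and sum to zero. Put
$$b(\sigma)=(b_1(\sigma),\ldots,b_n(\sigma)),\qquad M=\{m\in\ZZ^n:\textstyle\sum_i m_ib_i=0\}.$$
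The lattice $M$ has rank $d=n-\rk L$ and contains $\one=(1,\ldots,1)$. Its dual is $N=\ZZ^n/b(L)$. The images $v_i\in N$ of the basis vectors $e_i$ have degree one and span a cone $C$. We write $|s|=\sum_i s_i$.

\begin{proposition}\label{proj}
The map $R(G\times F)\to K(X_\theta)$ is a split surjection of $R(F)$-modules. In particular, $K(X_\theta)$ is projective. Its specialization at $1\in F$ is $K_0(X_\theta)$.
\end{proposition}

\begin{proof}
By \cite[Theorem 2.10]{HL}, restriction to the semistable locus is an equivalence on a subcategory of $D^b([V/G\times F])$ defined by bounds on the weights of certain cocharacters of $G$. Characters of $F$ preserve this subcategory, which gives the splitting. For the last claim, write $K_0(X_\theta)=K_0^F(X_\theta\times F)$ and apply the localization sequence to the inclusion of $F$ into an affine space.
\end{proof}

A \emph{chamber} $\zeta\subset L^\vee_\RR$ is a component of the complement of the cones spanned by fewer than $\rk L$ weights. It determines a triangulation
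$$\Sigma_\zeta=\{I\subseteq\{1,\ldots,n\}:\ \zeta\subseteq\cone(b_j,\,j\notin I)\}$$
of $C$. The $(\CC^*)^n$-equivariant Grothendieck ring of the corresponding $T$-semistable locus is
$$K_\zeta=\ZZ[R_1^{\pm1},\ldots,R_n^{\pm1}]\Big/\Big\la\prod_{i\in I}(1-R_i),\ I\notin\Sigma_\zeta\Big\ra.$$
It is a finite $\ZZ[M]$-module, and it is projective by the proof of Proposition \ref{proj}. Restriction to $T\times F$ gives $K_\zeta^F=K_\zeta\otimes_{\ZZ[M]}R(F)$, in which $R_i$ becomes $\ee^{b_i}$ times a character of $F$.

For a maximal $I\in\Sigma_\zeta$, setting $R_j=1$ for $j\notin I$ gives a map $K_\zeta\to K_I=\ZZ[\ZZ^I]$. The lattice $M$ embeds into $\ZZ^I$ with finite index $\Vol_I$. Put
$$\cA=\ZZ[M]\big[(1-R^m)^{-1},\ 0\ne m\in M\big].$$
The map $K_\zeta\to\bigoplus_IK_I$ is injective, and $1-R_i$ is invertible in $K_I\otimes\cA$ for $i\in I$. The Chinese remainder theorem therefore gives
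\begin{equation}\label{loc}
K_\zeta\otimes\cA=\bigoplus_IK_I\otimes\cA.
\end{equation}

We now return to $G$. Let $\rho$ be half the sum of the positive roots, and put $\delta=\prod_{\alpha>0}(1-\ee^{-\alpha})$. For $f\in R(T\times F)$ define
$$w*f=\ee^{w\rho-\rho}\,w(f),\qquad \Ind f=\sum_{w\in W}w(f/\delta)\in R(G\times F).$$
The map $\Ind$ is the pushforward from the flag variety $G/B$. It is $R(G\times F)$-linear, with $\Ind 1=1$ and $\Ind\delta=|W|$. Moreover,
\begin{equation}\label{weyl}
\Ind(w*f)=\sgn(w)\Ind f,\qquad \delta\Ind f=\sum_{w}\sgn(w)\,w*f.
\end{equation}

Call $\zeta$ \emph{adjacent} to $\theta$ if its closure contains $\theta$. If $v$ is stable for $G$, then $\theta$ is interior to $\cone(b_i,\,v_i\neq0)$, where $v_i$ here denotes the $i$th coordinate of $v$. Hence $v$ is $T$-semistable for every adjacent chamber. Restriction to $V^{ss}_\theta$, followed by pushforward along $[V^{ss}_\theta/B]\to X_\theta$, shows that $\Ind$ descends to a surjection
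$$p_\zeta:K_\zeta^F\longrightarrow K_0^{T\times F}(V_\theta^{ss})\longrightarrow K(X_\theta).$$

\begin{lemma}\label{kirwan}
Let $J_\theta\subset\CC[T]$ be the ideal generated by $\prod_{i\in I}(1-\ee^{-b_i})$ for all $I$ with $\theta\notin\cone(b_j,\,j\notin I)$. The sign component of $\CC[T]/J_\theta$ for the action $*$ has dimension at most $\rk K(X_\theta)$.
\end{lemma}

\begin{proof}
By \eqref{weyl}, this component is the image of $\delta R(G)_\CC$. In view of Proposition \ref{proj}, it suffices to prove that $\delta E\in J_\theta$ whenever $E\in R(G)$ vanishes on $X_\theta$.

Such an $E$ comes from the unstable locus. By \cite[\S\S12--13]{Kirwan}, this locus has an ordered stratification with strata $G\times^PY^\circ$ of the following form. There is a cocharacter $\lambda$ with $\theta(\lambda)<0$, the group $P\supseteq B$ is its parabolic subgroup, and $Y^\circ$ is open in the span $Y$ of the weight vectors with $b_i(\lambda)\ge0$. The proper map $G\times^PY\to V$ is an isomorphism over the stratum and sends everything else to deeper strata.

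The Grothendieck group of the stratum is a quotient of $R(P)$, and pushforward from $P/B$ maps $R(T)$ onto $R(P)$. By induction on the strata, $E$ is a sum of classes $\Ind(f\,[\OO_Y])$ with $f\in R(T)$. Each
$[\OO_Y]=\prod_{b_i(\lambda)<0}(1-\ee^{-b_i})$
lies in the $W$-stable ideal $J_\theta$. Now apply the second formula of \eqref{weyl}.
\end{proof}

\begin{example}\label{keyex}
Let $G=GL_2$ and $V={\rm Sym}^3\CC^2\oplus((\CC^2)^\vee)^{\oplus6}$. The weights are $(3,0),(2,1),(1,2),(0,3)$, together with six copies each of $(-1,0)$ and $(0,-1)$. This representation is not quasi-symmetric. No weight is proportional to $(1,1)$, so both $\theta_\pm=\det^{\pm1}$ are generic. The quotient $X_{\theta_-}$ is the total space of the symmetric cube of the tautological bundle on $Gr(2,6)$, while $X_{\theta_+}$ is an orbifold.
\end{example}

\section{Euler characteristics}\label{sec:chi}

In this section we compare the Euler pairings of the quotients by $G$ and $T$.

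\medskip

For $E\in K(X_\theta)$, let $\chi(E)$ be the alternating sum of the $F$-characters of its cohomology groups. These groups are finite modules over $\CC[V]^G$, so $\chi(E)$ is a rational function on $F$. The \emph{Euler pairing} is $\chi(\bar EE')$, where the bar denotes the dual.

In the same way we have $\chi_\zeta:K_\zeta\to\cA$. It is given by the localization formula (compare \cite[Section 4]{BH})
\begin{equation}\label{chi}
\chi_\zeta(f)=\sum_I\pr_I\Big(\frac f{\prod_{i\in I}(1-R_i^{-1})}\Big).
\end{equation}
The sum is over maximal $I\in\Sigma_\zeta$, and $\pr_I$ is the $\cA$-linear map which discards the monomials outside of $M$. Coset representatives of $\ZZ^I/M$ are orthonormal for $\pr_I(\bar fg)$. By \eqref{loc}, the pairing $\chi_\zeta(\bar fg)$ is therefore unimodular over $\cA$.

The value $\chi_\zeta(f)$ is a combination of Hilbert series of finite $\CC[V]^T$-modules. Its denominator may thus be taken to be a product of factors $1-R^{-m}$ with $0\ne m\in M\cap\ZZ^n_{\geq0}$. These remain nonzero on $F$, so $\chi_\zeta$ specializes to $K^F_\zeta$. The next statement is a $K$-theoretic form of Martin's integration formula \cite{Martin}, with $\theta$ allowed to lie on a wall for $T$.

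\begin{proposition}\label{martin}
If $\zeta$ is adjacent to $\theta$, then for all $f\in K_\zeta^F$,
$$\chi_\zeta(\bar\delta f)=\chi(p_\zeta f),\qquad \chi_\zeta(\delta\bar f)=\chi(\overline{p_\zeta f}).$$
\end{proposition}

\begin{proof}
The second formula is the first one for the opposite Borel subgroup. Both sides of the first are $R(F)$-linear, so we check it on generators.

Choose finitely many characters $\ee^{\eta_j}$ of $T$ which generate $K_\zeta^F$ over $R(F)$. After multiplying them by a common character, we may assume that all weights of $\bar\delta\ee^{\eta_j}$ lie in $\zeta$. For any $k\geq0$, the elements $f=\ee^{\eta_j+k\theta}$ are again generators with this property.

A line bundle whose weight lies in $\zeta$ has no higher cohomology on the toric quotient, and its sections extend to $V$, by Demazure vanishing or by \cite{Teleman}. Thus $\chi_\zeta(\bar\delta f)$ is the character of $(\CC[V]\otimes\bar\delta f)^T$. For $k\gg0$, Serre's theorems show that $\chi(p_\zeta f)$ is the character of $(\CC[V]\otimes\Ind f)^G$. The two agree by the Weyl character formula.
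\end{proof}

\section{Gamma series with values in $K(X_\theta)$}\label{sec:gamma}

We first define the series for $T$, and then push them forward to $X_\theta$.

\medskip

For $t\in\ft^\vee$ and $s\in\CC^n$, consider the entire function on $\ft$
$$\varphi_{t,s}(\sigma)=\frac{\ee^{\la t,\sigma\ra}}{\prod_{i=1}^n\Gamma(1+b_i(\sigma)+s_i)}.$$
Let $A$ be a finite-dimensional quotient algebra of $\CC[T]$. The map $\sigma\mapsto\exp(2\pi\ii\sigma)$ is a local isomorphism $\ft\to T$. So the germ of $\varphi_{t,s}$ at $\sigma$ defines an element $[\varphi_{t,s}]_\sigma$ of the local factor of $A$ at $\exp(2\pi\ii\sigma)$. It vanishes for $\sigma$ outside of finitely many cosets of $L$.

\begin{definition}
Put $\Gamma^A(t,s)=\sum_{\sigma\in\ft}[\varphi_{t,s}]_\sigma$. Let $K_{\zeta,s}$ be the fiber of $K_\zeta$ at $R^m=\ee^{2\pi\ii\, m\cdot s}$. It is a quotient of $\CC[T]$ by means of $R_i=\ee^{2\pi\ii s_i}\ee^{b_i}$. We write $\Gamma_\zeta(t,s)$ for the series with $A=K_{\zeta,s}$.
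\end{definition}

For a maximal $I\in\Sigma_\zeta$, let $\mu_{I,j}\in L_\QQ$ be the basis dual to $(b_j)_{j\notin I}$. For a large constant $c$, put
$$\Omega_\zeta=\{t\in\ft^\vee:\ {\rm Re}\la t,\mu_{I,j}\ra<-c\ \text{ for all }I,j\}.$$

\begin{proposition}
The series $\Gamma_\zeta$ converges absolutely on $\Omega_\zeta\times\CC^n$ to a holomorphic section of the vector bundle with fibers $K_{\zeta,s}$.
\end{proposition}

\begin{proof}
Put $l=b(\sigma)+s$. Holomorphic sections of this bundle over $\CC^n$ are the $L$-invariant holomorphic functions on
$$\big\{(\sigma,s):\ \{i:l_i\notin\ZZ\}\in\Sigma_\zeta\big\},$$
which is locally a reduced union of coordinate subspaces. By Cauchy's estimates, it suffices to prove that $\sum_{\lambda\in L}\varphi_{t,s}(\sigma+\lambda)$ converges normally on each component.

On a component where $l_j\in\ZZ$ for $j\notin I$, the terms vanish unless $l_j+b_j(\lambda)\geq0$ for these $j$. Since $\sum_ib_i(\lambda)=0$, Stirling's formula bounds the coefficients by $c_1c_2^{\|\lambda\|}$, with $c_2$ constant and $c_1$ locally bounded. This gives convergence for large $c$.
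\end{proof}

Let $\widehat C\subset\ZZ^n$ be the preimage of $C$. It consists of all $a$ such that $a+b(\mu)\geq0$ for some $\mu\in L_\RR$. The functions $\Phi_a(t)=\Gamma^A(t,s-a)$, for $a\in\widehat C$, satisfy
\begin{equation}\label{gkz}
\Phi_{a+e_i}=(\partial_{b_i}+s_i-a_i)\Phi_a,\qquad
\Phi_{a+b(\lambda)}=\ee^{\la t,\lambda\ra}\Phi_a\quad(\lambda\in L).
\end{equation}
This is a system on the torus $\cT=\ft^\vee/2\pi\ii L^\vee$. If we substitute $t=\sum_ib_i\log x_i$ and multiply $\Phi_a$ by $x^{s-a}$, it becomes the better behaved GKZ system of \cite{BHbb} with parameter $\sum_is_iv_i$. A germ of a solution is determined by the values of all $\Phi_a$ at one point. These values satisfy
\begin{equation}\label{euler}
\sum_im_i\Phi_{a+e_i}=\big(m\cdot(s-a)\big)\Phi_a,\qquad m\in M.
\end{equation}

Let $S_t$ be the span of the symbols $[a]$, $a\in\widehat C$, modulo the relations $[a+b(\lambda)]=\ee^{\la t,\lambda\ra}[a]$. It is a ring graded by $|a|$, isomorphic to $\CC[C\cap N]$. Let $Z$ be the ideal generated by the elements $\sum_im_i[e_i]$, $m\in M$. They are the logarithmic derivatives of the Laurent polynomial $\sum_i[e_i]$.

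\medskip

We say that a statement holds for \emph{large $s$} if, for each $s$, it holds after adding a sufficiently large integer multiple of $\one$. This does not change $K_{\zeta,s}$.

\begin{lemma}\label{span}
Let $A$ be a quotient algebra of $K_{\zeta,s}$, with $s$ large. At every point $t$, the vectors $\Gamma^A(t,s-a)$, $a\in\widehat C$, span $A$. This remains true after analytic continuation.
\end{lemma}

\begin{proof}
Suppose a linear function kills these vectors at one point. By \eqref{gkz} and the identity theorem, it kills them on all of $\Omega_\zeta$. We have
\begin{equation}\label{shift}
\Gamma^A(t+2\pi\ii\eta,s)=\ee^\eta\,\Gamma^A(t,s),\qquad\eta\in L^\vee,
\end{equation}
so it kills the ideal generated by all values of $\Gamma^A(\cdot,s)$.

At a point $\exp(2\pi\ii\sigma)$ of the spectrum of $A$, this series evaluates to $\ee^{\la t,\sigma\ra}$ times a Laurent series with constant term $\prod_i\Gamma(1+b_i(\sigma)+s_i)^{-1}$. For large $s$ this term is nonzero. Hence the ideal is all of $A$.
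\end{proof}

Let $\theta$ be generic and $s\in\ff$. Denote by $A_s$ and $K(X_\theta)_s$ the fibers of $K_0^{T\times F}(V_\theta^{ss})$ and $K(X_\theta)$ at $\ee^{2\pi\ii s}$.

\begin{definition}
For $k\in\ZZ^n$ and $\tau\in\ft^\vee$, put
$$\Gamma_\theta(\tau,s+k)=\Ind\,\Gamma^{A_s}(\tau-2\pi\ii\rho,\,s+k)\ \in K(X_\theta)_s.$$
Let $\Omega_\theta$ be the convex hull of the sets $\Omega_\zeta$, over all $\zeta$ adjacent to $\theta$.
\end{definition}

The closures of the adjacent chambers cover a neighborhood of $\theta$. So for each $\tau_0$, the domain $\Omega_\theta$ contains $\tau_0+\theta\log q$ for small $q>0$. In particular it meets $\fz=(\ft^\vee)^W$, which the individual $\Omega_\zeta$ need not do. From now on we use $t=\tau-2\pi\ii\rho$.

\begin{proposition}\label{gammaG}
The series $\Gamma_\theta$ converges on $\Omega_\theta$. On $\Omega_\zeta$, for $\zeta$ adjacent to $\theta$, it equals $p_\zeta\Gamma_\zeta(t,s+k)$. Near $\Omega_\theta\cap\fz$ it satisfies
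$$\Gamma_\theta(w\tau,s+wk)=\sgn(w)\,\Gamma_\theta(\tau,s+k).$$
\end{proposition}

\begin{proof}
The algebra $A_s$ is a quotient of $K_{\zeta,s}$ for every adjacent $\zeta$. So $\Gamma^{A_s}$ converges absolutely on each $\Omega_\zeta$, where it is the image of $\Gamma_\zeta$. In each local factor of $A_s$, it is an invertible exponential times a Laurent series in the $\ee^{\la t,\lambda\ra}$. The domain of absolute convergence of such a series is convex in $t$. This proves the first two claims.

The group $W$ acts on $A_s$, and $w\Gamma^{A_s}(t,s+k)=\Gamma^{A_s}(wt,s+wk)$. By \eqref{shift},
$$w*\Gamma^{A_s}(\tau-2\pi\ii\rho,s+k)=\Gamma^{A_s}(w\tau-2\pi\ii\rho,s+wk).$$
The last claim now follows from \eqref{weyl}.
\end{proof}

\begin{remark}\label{rem:I}
Apply $|W|^{-1}\prod_{\alpha>0}2\pi\ii\,\partial_\alpha$ to $\Gamma_\theta(\tau,s)$ and restrict to $\fz$. The result is \eqref{principal}, in which the poles of the individual terms cancel. Under the hypotheses of \cite{Webb}, this is the quasimap $I$-function of $X_\theta$ divided by the Gamma class, up to the usual normalizations. We will not use this interpretation.
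\end{remark}

\section{The toric case}\label{sec:toric}

In this section we prove integrality for the torus along arbitrary paths. The cycles attached to simplices that we use were studied by Matsubara-Heo \cite{MH}. Identifying two lattices by unimodularity follows Iritani's argument for compact toric orbifolds \cite{Iritani}.

\medskip

Consider the manifold
$$Y_t=\Big\{\xi\in\CC^n:\ \sum_i\xi_ib_i=t,\quad H(\xi):=\sum_i\ee^{\xi_i}=1\Big\}.$$
Let $R^m$, for $m\in M$, act on it by translation by $-2\pi\ii m$. The quotient $Y_t/M$ is a hypersurface in a torus of dimension $d$. Choose a nonempty Zariski open subset $\cT^\circ\subset\cT$ over which $\sum_i[e_i]$ is Newton nondegenerate and these hypersurfaces form a topological fiber bundle. Over $\cT^\circ$ we use two standard facts.
\begin{itemize}
\item The ring $S_t/Z$ vanishes in degrees above $d$, and $Y_t/M$ has Euler characteristic $(-1)^{d-1}\sum_I\Vol_I$ \cite{Kou}.
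\item The homology of a generic rank one local system pulled back from the torus to $Y_t/M$ is concentrated in degree $d-1$ \cite{GL}.
\end{itemize}
It follows that $\cH_t=H_{d-1}(Y_t,\ZZ)\otimes\cA$, taken modulo torsion, is a local system of $\cA$-modules of rank $\sum_I\Vol_I=\rk K_\zeta$.

\begin{proposition}\label{toric}
Let $\gamma$ be a path in $\ft^\vee$ from $\Omega_\zeta$ to $\Omega_{\zeta'}$ that lies over $\cT^\circ$. There is an isomorphism of $\ZZ[M]$-modules $U:K_\zeta\to K_{\zeta'}$ which preserves the Euler pairing and takes the continuation $\Gamma_\zeta^\gamma(t,s)$ to $\Gamma_{\zeta'}(t,s)$ for every $s\in\CC^n$.
\end{proposition}

\begin{proof}
We first show that the continuation exists and is holomorphic in $s$. Since $S_t/Z$ vanishes in degree $d+1$, equations \eqref{gkz} and \eqref{euler} express the first derivatives of the $\Phi_a$ with $|a|\le d$ in terms of these same functions. There are finitely many such $a$ modulo $b(L)$. Locally over $\cT^\circ$, the coefficients are holomorphic in $t$ and polynomial in $s$. The claim follows from the theory of linear ordinary differential equations. By extending $\gamma$, we may assume that its ends lie as deep in $\Omega_\zeta$ and $\Omega_{\zeta'}$ as we wish.

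\medskip
\noindent\emph{Step 1: cycles.} Fix a maximal $I\in\Sigma_\zeta$, with complement $J$. Write $\mu_j=\mu_{I,j}$ and $q_j=\ee^{\la t,\mu_j\ra}$. Eliminating the $\xi_j$, we see that $Y_t\subset\CC^I$ has the equation
$$\sum_{i\in I}\ee^{\xi_i}+\sum_{j\in J}q_j\exp\Big(-\sum_{i\in I}b_i(\mu_j)\xi_i\Big)=1.$$
At $q=0$, all monomials $R^a$ with $a\in\ZZ^I$ act by translations. The real locus $D_I$ is an open simplex. Its regularization is the Pochhammer cycle $P_I$, a compact cycle which equals $\prod_{i\in I}(1-R_i)D_I$ in locally finite homology.

Put $\la\beta,\beta'\ra=\sum_a(R^a\beta\cdot\beta')R^a$ for cycles $\beta,\beta'$. The intersection formula for a simplex \cite{KY} reads
$$\la D_I,D_I\ra=\epsilon\,\frac{1-\prod_{i\in I}R_i^{-1}}{\prod_{i\in I}(1-R_i^{-1})}.$$
Here $D_I$ stands for $P_I/\prod_{i\in I}(1-R_i)$, and the sign $\epsilon$ depends only on $d$.

The translates of $P_I$ are finite in number modulo $M$. For small $q$ they therefore deform into $Y_t$, with the same intersection numbers. Using \eqref{loc}, we obtain a map
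$$\jmath_\zeta:K_\zeta\otimes\cA\to\cH_t,\qquad (f_I)\mapsto\sum_If_ID_I.$$
On the cycles attached to $I$, the quantities $|\ee^{\xi_i}|$ are bounded below for $i\in I$, and they are arbitrarily small for $i\notin I$. So cycles attached to different simplices are disjoint. In the intersection pairing on $\cH_t$, the sum runs over $a\in M$ only. Comparison with \eqref{chi} gives
\begin{equation}\label{isom}
\la\jmath_\zeta f,\jmath_\zeta g\ra=\epsilon\,(1-R^{-\one})\,\chi_\zeta(\bar fg).
\end{equation}
The right side is unimodular over $\cA$. Hence $\jmath_\zeta$ is injective and its image is a direct summand. The ranks are equal, so $\jmath_\zeta$ is an isomorphism.

\medskip
\noindent\emph{Step 2: periods.} Let $\omega$ be the form on $Y_t$ obtained by dividing by $dH$ the volume form that $M$ defines on the affine space $\sum_i\xi_ib_i=t$. We orient each $D_I$ by $\omega$. Suppose that $m\cdot s\notin\ZZ$ for all nonzero $m\in M$, and put
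$$\Pi(\beta)=\Gamma(-|s|)\int_\beta\ee^{-s\cdot\xi}\,\omega.$$
Since $\Pi(R^m\beta)=\ee^{2\pi\ii\,m\cdot s}\Pi(\beta)$, the map $\Pi$ is defined on $\cH_t$ for very general $s$.

The function $H$ is homogeneous of degree one in the $\ee^{\xi_i}$. For a monomial $\psi$ of degree $\kappa$ and a compact cycle, it follows that
$$\frac{\partial}{\partial q_j}\,\Gamma(\kappa)\int\psi\,\omega=-\Gamma(\kappa+1)\int\psi\,\frac{\partial H}{\partial q_j}\,\omega.$$
Indeed, the derivative of $\int\psi\,\omega$ is minus the derivative in $h$ of the second integral taken over $H=h$, and that integral is proportional to $h^\kappa$.

This determines the Taylor expansion in $q$. For $k\in\ZZ_{\ge0}^J$, put $\sigma_k=\sum_j(k_j-s_j)\mu_j$ and $l=b(\sigma_k)+s$. Then $l_j=k_j$ for $j\in J$, and
$$\ee^{-s\cdot\xi}\prod_{j\in J}\ee^{k_j\xi_j}=\ee^{\la t,\sigma_k\ra}\prod_{i\in I}\ee^{-l_i\xi_i}.$$
Each Taylor coefficient is a Dirichlet integral, and we find
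$$\Pi(fD_I)=\frac1{\Vol_I}\sum_kf(\ee^{2\pi\ii l})\,\ee^{\la t,\sigma_k\ra}\prod_{j\in J}\frac{(-1)^{k_j}}{k_j!}\prod_{i\in I}\Gamma(-l_i).$$
The value of $\pr_I$ at $s$ is the average over the $\Vol_I$ points of the spectrum of the fiber of $K_I$. We also have
$$\Gamma(-l_i)=\frac{-2\pi\ii\,\ee^{-\pi\ii l_i}}{(1-\ee^{-2\pi\ii l_i})\,\Gamma(1+l_i)},\qquad |l|=|s|.$$
Together with \eqref{chi}, these give
\begin{equation}\label{period}
\Pi(\jmath_\zeta f)=(-2\pi\ii)^d\,\ee^{-\pi\ii|s|}\,\chi_\zeta\big(f\,\Gamma_\zeta(t,s)\big).
\end{equation}

\medskip
\noindent\emph{Step 3: transport.} Parallel transport in $\cH$ along $\gamma$ gives an isomorphism $U_0:K_\zeta\otimes\cA\to K_{\zeta'}\otimes\cA$. It is an isometry by \eqref{isom}. Define $Ug=\overline{U_0\bar g}$. Then $U$ is also an $\cA$-linear isometry, and
$\chi_{\zeta'}(U_0f\cdot Ug)=\chi_\zeta(fg)$.
By \eqref{period},
$$\chi_\zeta(f\,\Gamma_\zeta^\gamma)=\chi_{\zeta'}(U_0f\cdot\Gamma_{\zeta'})$$
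for all $f$. Hence $U\Gamma_\zeta^\gamma=\Gamma_{\zeta'}$ for very general $s$.

\medskip
\noindent\emph{Step 4: removing the denominators.} Let $f\in K_\zeta$ and $s_0\in\CC^n$, and let $t$ be the end of $\gamma$. By Lemma \ref{span}, near $s_0$ we can write $f$ as a combination of the sections $s\mapsto\Gamma^\gamma_\zeta(t,s+k)$, $k\in\ZZ^n$, with holomorphic coefficients. Then $Uf$ is the same combination of the $\Gamma_{\zeta'}(t,s+k)$, so it is holomorphic at $s_0$.

Embed $K_{\zeta'}$ as a direct summand of a free $\ZZ[M]$-module. The coordinates of $Uf$ lie in $\cA$ and have no poles. The polynomials $1-R^m$ are primitive, so Gauss's lemma puts these coordinates in $\ZZ[M]$. Thus $UK_\zeta\subseteq K_{\zeta'}$, and the reverse path gives equality. The identity $U\Gamma_\zeta^\gamma=\Gamma_{\zeta'}$ extends to all $s$ by continuity.
\end{proof}

\section{Anti-invariant solutions}\label{sec:anti}

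We now single out the components of $\Gamma_\theta$ among the solutions of \eqref{gkz}, by a condition that does not involve $\theta$.

\begin{definition}
For $s\in\ff$ and a point of $\fz$, let $\Sol^-_s$ be the space of holomorphic germs on $\ft^\vee$, at this point, of solutions of \eqref{gkz} that satisfy
$$\Phi_{wa}(w\tau-2\pi\ii\rho)=\sgn(w)\,\Phi_a(\tau-2\pi\ii\rho),\qquad w\in W.$$
\end{definition}

By Proposition \ref{gammaG}, composing $\Gamma_\theta(\tau,s-a)$ with linear functions gives a map
\begin{equation}\label{framing}
\Gamma_\theta:K(X_\theta)_s^\vee\longrightarrow\Sol_s^-
\end{equation}
at each point of $\Omega_\theta\cap\fz$. By Lemma \ref{span}, it is injective for large $s$. The following bound shows that it is generically surjective. We do not assume that $S_t/Z$ has finite dimension.

\begin{proposition}\label{bound}
Let $\theta$ be generic and $\tau_0\in\fz$. For all but countably many $q>0$, and for all $s\in\ff$, we have
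$\dim\Sol^-_s\le\rk K(X_\theta)$ at the point $\tau_0+\theta\log q$.
\end{proposition}

\begin{proof}
Put $t_0=\tau_0-2\pi\ii\rho$ and $t=t_0+\theta\log q$. Since $wt-t\in2\pi\ii L^\vee$, the formula $w[a]=[wa]$ defines an action of $W$ on $S_t$. An element of $\Sol^-_s$ is determined by the linear function $[a]\mapsto\Phi_a(t)$. This function transforms by the sign character and kills the relations \eqref{euler}, whose leading terms span $Z$. Therefore
$$\dim\Sol_s^-\le\dim(S_t/Z)^{\sgn}.$$

We let $q$ tend to zero. For $a\in\widehat C$ define
$$h(a)=\min\{\theta(\mu):\ \mu\in L_\RR,\ a+b(\mu)\geq0\}.$$
The minimum is taken over a nonempty compact rational polytope. A point $\mu$ of the polytope is a minimizer if and only if
\begin{equation}\label{kkt}
\theta\in\cone\big(b_i:\ a_i+b_i(\mu)=0\big).
\end{equation}
The function $h$ is $W$-invariant. It satisfies $h(a+e_i)\le h(a)$ and $h(a+b(\lambda))=h(a)-\theta(\lambda)$. For the rescaled symbols $\la a\ra=q^{h(a)}[a]$ we get
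$$\la a+b(\lambda)\ra=\ee^{\la t_0,\lambda\ra}\la a\ra,\qquad
[e_i]\,\la a\ra=q^{h(a)-h(a+e_i)}\la a+e_i\ra.$$
Thus all the $S_t$ are identified with one graded representation $S$ of $W$, and multiplication by $[e_i]$ has a limit $y_i$ at $q=0$. The $y_i$ commute. Let $Q$ be the quotient of $S$ by the images of the operators $\sum_im_iy_i$, $m\in M$. It is a module over $\CC[\ft]$, with $b_i$ acting as $y_i$.

In each degree, $(S_t/Z)^{\sgn}$ is the cokernel of a finite matrix whose entries are polynomials in a fractional power of $q$. For all but finitely many $q>0$, its rank is at least its rank at $q=0$. So it remains to prove that $\dim Q^{\sgn}\le\rk K(X_\theta)$.

\medskip

For $\mu\in L_\QQ$ put $a_\mu=-\lfloor b(\mu)\rfloor$ and $g=\exp(-2\pi\ii\mu)\in T$. Define
$$u_g=\ee^{\la t_0,\mu\ra}\la a_\mu\ra$$
if $\mu$ is a minimizer for $a_\mu$, and $u_g=0$ otherwise. This element does not change when we add an element of $L$ to $\mu$, so it depends only on $g$. From $wt_0-t_0=-2\pi\ii(w\rho-\rho)$ we obtain
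\begin{equation}\label{cocycle}
w\,u_g=\ee^{w\rho-\rho}(wg)\;u_{wg}.
\end{equation}

The $u_g$ generate $Q$. Indeed, let $\mu$ be a rational minimizer for $a$. Then $a\geq a_\mu$, and so
$$h(a)\le h(a_\mu)\le\theta(\mu)=h(a).$$
Hence $\mu$ is a minimizer for $a_\mu$, and $\la a\ra=y^{a-a_\mu}\la a_\mu\ra$.

Next we find relations. Put $I_g=\{i:b_i(\mu)\in\ZZ\}$, and suppose that
\begin{equation}\label{nonface}
I\subseteq I_g,\qquad\theta\notin\cone(b_j,\ j\in I_g\setminus I).
\end{equation}
By \eqref{kkt}, $\mu$ is not a minimizer for $a_\mu+\sum_{i\in I}e_i$. Thus $\prod_{i\in I}y_i$ kills $u_g$. Let $Q_g$ be the quotient of $\CC[\ft]$ by the products $\prod_{i\in I}b_i$ for all $I$ as in \eqref{nonface}. We have constructed a surjection
$$\bigoplus_gQ_g\,u_g\longrightarrow Q,$$
where $g$ runs over the elements of finite order in $T$. It is $W$-equivariant for the action given by \eqref{cocycle}.

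\medskip

Finally, compare this with the ring $\CC[T]/J_\theta$ of Lemma \ref{kirwan}. Near $g$, the function $1-\ee^{-b_i}$ is a unit if $i\notin I_g$. If $i\in I_g$, it is a unit times $b_i$ in exponential coordinates centered at $g$. So $Q_g$ is the associated graded ring of $\CC[T]/J_\theta$ at $g$. The action $*$ induces on these graded rings exactly the action \eqref{cocycle}.

Take any finite $W$-stable set of points $g$, and truncate each $Q_g$ in the same degree. By the Chinese remainder theorem, the sum of the truncations is the associated graded of a quotient of $\CC[T]/J_\theta$. By Lemma \ref{kirwan}, its sign component has dimension at most $\rk K(X_\theta)$. These sums exhaust $\bigoplus_gQ_gu_g$, which finishes the proof.
\end{proof}

\section{The theorems}\label{sec:thm}

We begin by choosing $\Delta$. The system \eqref{gkz} is holonomic, and its characteristic variety lies in an algebraic conic Lagrangian that does not depend on $s$ \cite{GKZ,BHbb}. By Kashiwara's constructibility theorem \cite[Chapters VIII and XI]{KS}, there is an algebraic Whitney stratification of $\cT$, independent of $s$, along whose strata the sheaf of holomorphic solutions is locally constant. In addition, each point has a small ball around it, independent of $s$, to which all germs of solutions at that point extend.

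The map $\tau\mapsto\tau-2\pi\ii\rho$ embeds $\cT_G$ into $\cT$. One stratum meets the image in a Zariski dense open set, and we let $\Delta$ be the complement of this set. Germs of solutions can then be continued along any path in $\fz$ that avoids $\Delta$. Since $W$ fixes the path pointwise, anti-invariance is preserved. So $\Sol^-_s$ is a local system on the complement of $\Delta$ in $\fz$.

\begin{theorem}\label{main}
Let $\theta_\pm$ be generic characters, and let $\gamma$ be a path in $\fz$ from $\Omega_{\theta_+}$ to $\Omega_{\theta_-}$ that avoids $\Delta$. There is a unique isomorphism of $R(F)$-modules $U_\gamma:K(X_{\theta_+})\to K(X_{\theta_-})$ such that
$$U_\gamma\,\Gamma^\gamma_{\theta_+}(\tau,s+k)=\Gamma_{\theta_-}(\tau,s+k)\qquad\text{for all }s\in\ff,\ k\in\ZZ^n.$$
It satisfies $\chi(\overline{U_\gamma E}\cdot U_\gamma E')=\chi(\bar EE')$. For large $s$, the diagram
$$
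\begin{array}{ccc}
K(X_{\theta_+})_s^\vee&\stackrel{(U_\gamma^{-1})^\vee}\longrightarrow&K(X_{\theta_-})_s^\vee\\[.3em]
\Gamma_{\theta_+}\downarrow\quad&&\quad\downarrow\Gamma_{\theta_-}\\[.3em]
\Sol^-_s&\stackrel{\gamma}\longrightarrow&\Sol^-_s
\end{array}
$$
is a commutative diagram of isomorphisms.
\end{theorem}

\begin{proof}
The complement of $\Delta$ in $\fz$ is connected, so Proposition \ref{bound} bounds the rank of the local system $\Sol^-_s$. For large $s$, the injective maps \eqref{framing} are therefore bijective at both ends of $\gamma$. We obtain a linear isomorphism
$$U_s:K(X_{\theta_+})_s\to K(X_{\theta_-})_s$$
which takes $\Gamma^\gamma_{\theta_+}(\tau,s-a)$ to $\Gamma_{\theta_-}(\tau,s-a)$ for all $a\in\widehat C$. By Lemma \ref{span}, it is unique and does not change when $s$ increases by $\one$. So it has the stated property for every $k\in\ZZ^n$. We must show that the maps $U_s$ come from a single integral map.

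\medskip

Choose chambers $\zeta_\pm$ adjacent to $\theta_\pm$, and write $p_\pm=p_{\zeta_\pm}$. Cover $\gamma-2\pi\ii\rho$ by a chain of the balls described above. The complement of $\cT^\circ$ has real codimension at least two, so we can choose a path $\gamma'$ over $\cT^\circ$ as follows. It starts in $\Omega_{\zeta_+}$, runs inside $\Omega_{\theta_+}$ to the first ball, follows the chain, and then runs inside $\Omega_{\theta_-}$ to $\Omega_{\zeta_-}$. This path does not depend on $s$.

Proposition \ref{toric}, applied to $\gamma'$, gives an isometry $U:K^F_{\zeta_+}\to K^F_{\zeta_-}$. By Proposition \ref{gammaG}, at the end of $\gamma'$ we have
$$U_s\,p_+\Gamma_{\zeta_+}^{\gamma'}(t,s+k)=\Gamma_{\theta_-}(\tau,s+k)=p_-U\,\Gamma^{\gamma'}_{\zeta_+}(t,s+k).$$
The vectors $\Gamma^{\gamma'}_{\zeta_+}(t,s+k)$ span $K_{\zeta_+,s}$. Hence $U_sp_+=p_-U$ on this fiber.

If $f\in\ker p_+$, then $p_-Uf$ vanishes in every fiber of the projective module $K(X_{\theta_-})$, so it is zero. The same argument applies to $U^{-1}$. Since $p_\pm$ are surjective over the integers, $U$ descends to an isomorphism $U_\gamma$ with $U_\gamma p_+=p_-U$. Its fibers are the $U_s$, which also proves uniqueness.

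\medskip

It remains to compare the pairings. Lift $E$ and $E''=U_\gamma E'$ to $R(G\times F)$, and consider
$$\nu=\chi_{\zeta_-}\big(\overline{U(\delta E)}\cdot\delta E''\big)
=\chi_{\zeta_+}\big(\bar\delta\bar E\cdot U^{-1}(\delta E'')\big).$$
Because $\Ind\delta=|W|$, we have
$$p_-U(\delta E)=|W|\,U_\gamma E,\qquad p_+U^{-1}(\delta E'')=|W|\,E'.$$
The second formula of Proposition \ref{martin}, applied to the first expression, gives $\nu=|W|\,\chi(\overline{U_\gamma E}\cdot U_\gamma E')$. The first formula, applied to the second expression, gives $\nu=|W|\,\chi(\bar EE')$.
\end{proof}

A loop in $\cT_G\setminus\Delta$ lifts to a path from $\tau$ to $\tau+2\pi\ii\eta$, where $\eta$ is a character of $G$. By \eqref{shift}, this translation multiplies $\Gamma_\theta$ by the line bundle $\ee^\eta$. Theorem \ref{main} with $\theta_+=\theta_-$ thus shows that the whole monodromy of $\Gamma_\theta$ consists of integral isometries of $K(X_\theta)$.

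For the last statement, note that taking duals gives a linear map $K(X_\theta)_{-s}\to K(X_\theta)_s$.

\begin{theorem}\label{duality}
Let $s\in\ff$ be such that $\ee^{2\pi\ii s}$ is not a pole of the Euler characteristics, and let $k,k'\in\ZZ^n$. Then
$$\chi\Big(\overline{\Gamma_\theta(\tau,-s+k)}\cdot\Gamma_\theta(\tau,s+k')\Big),\qquad\tau\in\Omega_\theta\cap\fz,$$
is a rational function on $\cT_G$. It is the same function for all generic $\theta$.
\end{theorem}

\begin{proof}
By Theorem \ref{main} and the preceding paragraph, this function extends to a single-valued holomorphic function on $\cT_G\setminus\Delta$, independent of $\theta$. Up to a monomial factor, each component of a Gamma series solves an ordinary GKZ system for the vectors $v_i$. These vectors lie in a hyperplane, so the system is regular holonomic \cite{Hotta}. Regularity is preserved by restriction to $\cT_G$. The function therefore has moderate growth on a compactification of $\cT_G\setminus\Delta$, and so it is rational.
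\end{proof}

\section{Examples}\label{sec:ex}

\begin{example}
In Example \ref{keyex}, the series \eqref{principal} at $s=0$ is a sum of germs of
$$\frac{\ee^{\tau(\sigma_1+\sigma_2)}\,\Gamma(1+\sigma_1-\sigma_2)\,\Gamma(1+\sigma_2-\sigma_1)}
{\Gamma(1-\sigma_1)^6\,\Gamma(1-\sigma_2)^6\prod_{j=0}^3\Gamma(1+j\sigma_1+(3-j)\sigma_2)}.$$
For ${\rm Re}\,\tau\gg0$ it takes values in $K_0(Gr(2,6))_\CC$, of dimension $15$. Theorem \ref{main} says that its continuation to ${\rm Re}\,\tau\ll0$ differs from the orbifold series by a matrix in $GL_{15}(\ZZ)$.

The equality of ranks can be checked directly. The $F$-fixed locus of $X_{\theta_+}$ has two components. One is the classifying stack of the stabilizer $\mu_3\wr S_2$ of a nondegenerate binary cubic, a group with $9$ irreducible representations. The other is a $\PP^5$, which contributes $6$.
\end{example}

\begin{example}
The theorem also applies to compact Calabi--Yau varieties, even when there is only one generic phase. Let $G=GL_2$ and $V=(\CC^2)^{\oplus7}\oplus(\det^{-1})^{\oplus7}$. The character $\theta=\det$ is generic, and $X_\theta$ is the total space of $\OO(-1)^{\oplus7}$ over $Gr(2,7)$. The opposite character, which gives the Pfaffian phase, is not generic.

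Let $Y\subset Gr(2,7)$ be a smooth intersection of seven hyperplanes. Put $h=\sigma_1+\sigma_2$, and let $\Gamma_Y$ be the sum of the germs at the points of $\ZZ_{\geq0}^2$ of
$$\frac{\ee^{\tau h}\,\Gamma(1+h)^7\,\Gamma(1+\sigma_1-\sigma_2)\,\Gamma(1+\sigma_2-\sigma_1)}{\Gamma(1+\sigma_1)^7\,\Gamma(1+\sigma_2)^7}.$$
Take $s=0$, and let $k$ be $-1$ on the last seven coordinates and $0$ on the others. By the reflection formula, the operator of Remark \ref{rem:I} takes $\Gamma_\theta(\tau,k)$ to
$$(-2\pi\ii)^{-7}\,[\OO_Y]\cdot\Gamma_Y(\tau+7\pi\ii).$$
The Euler pairing on $K_0(Gr(2,7))$ is unimodular, so every integral linear function on this group has the form $\chi(E\otimes-)$. It follows that the central charges
$$\chi(Y,\,E|_Y\cdot\Gamma_Y),\qquad E\in K_0(Gr(2,7)),$$
form a lattice which is preserved by the entire monodromy, including the monodromy around the Pfaffian point.
\end{example}

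\end{document}
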